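\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\eps}{\epsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\br}[1]{\langle #1 \rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1:}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\title{Dressed One-Particle States for a Class of Translation
Invariant Models with a Self-Interacting Photon Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
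We study lattice electrodynamics in three space dimensions with a weak
self-interaction of Euler--Heisenberg type and no infrared cutoff. We
prove that the photon is an exact particle: outside a small ball of
momenta, the infinite volume two-point function has a sharp mass shell
at the lower edge of its spectrum. For an electron coupled to this
field, with small charge, we prove that at most momenta the ground
state is close to a Faddeev--Kulish state, uniformly in the volume.
\end{abstract}

\section{Introduction}

A Hilbert space description of quantum electrodynamics has to begin
with its one-particle states. One fixes the total momentum and asks
whether the bottom of the energy spectrum is an eigenvalue. For the
electron of non-relativistic QED much is known. Hasler and Herbst
\cite{HH} proved that there is no ground state in Fock space wherever
the velocity exists and is nonzero. Such states do exist in the
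coherent representations proposed by Faddeev and Kulish \cite{FK}.
Following Fr\"ohlich's work on the Nelson model \cite{F73}, this was
shown in \cite{CF,CFP} for small coupling. Hasler and Siebert \cite{HS}
showed it for any coupling and almost all small momenta, assuming an
energy inequality if there is spin. For the relativistic theory see
Buchholz \cite{B}.

In the models just mentioned the radiation field is free as long as no
charge is present. This is not so in a theory with pair creation. There
the vacuum is polarized throughout space and photons scatter off each
other. No Fock space is given in advance, and the one-particle question
has to be asked for the photon as well.

Rigorous work on interacting massless lattice fields has concentrated
on long distances. It includes the Coulomb phase of the $U(1)$ theory
\cite{G,FS} and Gaussian scaling limits \cite{GK,Gr,NS}. Such results
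concern the limit of zero momentum, and they cannot tell a particle
from a narrow resonance. Exact mass shells have been constructed for
lattice systems with a gap \cite{Sc,Y}, where they are the input for
scattering theory \cite{BDN}. Without a gap, the examples known to us
rest on Lorentz invariance \cite{ES}, on a conserved particle number,
or on integrability. We have found no proof for a gapless interacting
field that has none of these.

In this paper we give one. The model is non-compact lattice
electrodynamics with magnetic energy density $\frac12 B^2+U(B)$, where
$U$ is small and smooth. Terms of this kind describe the effect of
heavy virtual pairs. We show that the lowest state of momentum $k$ is
close to the vector obtained by applying the field to the interacting
vacuum, with an error independent of the volume. It follows that the
infinite volume theory has a photon mass shell. The photon is treated
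in Sections \ref{sec:phdef} and \ref{sec:phpro}. In Sections
\ref{sec:eldef} and \ref{sec:elpro} we add an electron and identify its
photon cloud. The cloud has the Faddeev--Kulish form, with the free
frequency replaced by a covariance of the interacting vacuum.

The results have limits. The self-interaction stands in for the Dirac
sea, which we do not treat. The photon theorem omits a ball of momenta
around zero, which shrinks with the coupling, and it concerns the lower
of the two polarizations. The electron theorem holds in the mean over
the total momentum.

The proof rests on a pull-through formula for the interacting vacuum.
After dividing by the vacuum wave function, the gradient with respect
to the field serves as an annihilation operator. The photon frequency
is then replaced by a field dependent matrix $W$. This is the
intertwining relation of Helffer and Sj\"ostrand \cite{HSj}, and $W$ is
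controlled by the theorems of Brascamp and Lieb \cite{BL}. For massive
classical systems the relation was used to isolate one-particle
contributions in \cite{Sj,BM}. In the massless case the
Brascamp--Lieb bounds fall short of a soft photon estimate by a full
power of the frequency. We recover half of it by showing that the
fluctuations of $W$ at long distances cost energy. This is a
sensitivity estimate in the spirit of stochastic homogenization
\cite{NS,GO}. The other half comes from localizing the cloud around the
particle. We begin by describing the field.

\section{The Interacting Photon Field}
\label{sec:field}

Let $\Lambda=(\Z/L\Z)^3$ and $\Lambda^*=(2\pi/L)\Lambda\subset
\TT^3=(\R/2\pi\Z)^3$. We write $|\cdot|$ for the distance to the origin
and $\br{x}=1+|x|$. On $\kk=\ell^2(\Lambda;\C^3)$ we use the Fourier
transform $\hat v(q)=L^{-3/2}\sum_x e^{-iq\cdot x}v(x)$. Let $\Omega$
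be multiplication of $\hat v$ by
$$
\omega(q)=\Big(\sum_{j=1}^3|e^{iq_j}-1|^2\Big)^{1/2}.
$$
Negative powers of $\Omega$ are defined to vanish on constants. We
form $\curl$ with forward and $\dv$ with backward differences. Then
$D=(\curl,\dv)$ satisfies $D^*D=\Omega^2$. Let $\hh\subset\kk$ consist
of the fields with zero divergence and zero sum, let $\Pi$ be the
projection onto $\hh$, and let $\hh_\R$ be the real part of $\hh$. For
$A\in\hh_\R$ put $B=\curl A$. The Hamiltonian of the field is
$$
H_f=-\tfrac12\Delta_A+V(A),\qquad
V(A)=\sum_{x\in\Lambda}\big(\tfrac12|B(x)|^2+U(B(x))\big),
$$
on $L^2(\hh_\R)$. Throughout, $U:\R^3\to\R$ is smooth, its derivatives
of order two and higher are bounded, and
$$
|U''|\le\eps,\qquad |U'''|\le\eps
$$
as multilinear forms, with $\eps\le\frac12$. An example is
$U(B)=\eps\sum_j(1-\cos B_j)$.

The operator $H_f$ has discrete spectrum and a positive normalized
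ground state $\psi=e^{-S}$, the vacuum, with energy $E_0$. Division by
$\psi$ takes $H_f-E_0$ to
$$
\LL=-\tfrac12\Delta+\nabla S\cdot\nabla=\tfrac12\nabla^*\nabla
\quad\text{on } L^2(\mu),\qquad d\mu=\psi^2dA .
$$
Here and below $\nabla$ is the gradient in $A$. We set $W=S''$ and
$T=S'''$. A bar over $W$ or another function of $A$ denotes its mean
with respect to $\mu$. The following lemma is due to Brascamp and Lieb
\cite{BL}.

\begin{lemma}\label{lem:bl}
For every $A$ we have $(1-\eps)\Omega\le W(A)\le(1+\eps)\Omega$ on
$\hh$.
\end{lemma}

\begin{proof}
Let $\Omega_0=(1\mp\eps)\Omega$. Then $V_0=V-\frac12\|\Omega_0A\|^2$ is
convex for the upper sign and concave for the lower one. Up to
normalization, $\psi(A)e^{(A,\Omega_0A)/2}$ is the limit as
$t\to\infty$ of
$\EE\exp(-\int_0^tV_0(e^{-s\Omega_0}A+Z_s)ds)$, where $Z$ is an
Ornstein--Uhlenbeck process started at $0$. This expectation is
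log-concave in $A$ in the first case, by Pr\'ekopa's theorem. It is
log-convex in the second, by H\"older's inequality.
\end{proof}

The variance inequality of \cite{BL} bounds the variance of $f$ by
$\int(\nabla f,(2W)^{-1}\nabla f)d\mu$. Hence
\begin{equation}\label{eq:poincare}
\inf_{c\in\C}\|f-c\|\le\|\Omega^{-1/2}\nabla f\| .
\end{equation}
The same holds if $\mu$ is multiplied by the exponential of a linear
function. Our pull-through formula is
\begin{equation}\label{eq:pull}
\nabla\LL=K\nabla,\qquad K:=\LL+W .
\end{equation}
If $U=0$, then $W=\Omega$ and $(2\Omega)^{-1/2}\nabla$ is the usual
annihilation operator.

It is convenient to extend $W$ to $\kk$ by setting $W=(1+\eps)\Omega$
on $\hh^\perp$, and to extend $T$ by zero. Differentiating the equation
$H_f\psi=E_0\psi$ gives
\begin{equation}\label{eq:riccati}
\LL W+W^2=M:=D^*(1+a)D,\qquad (\LL+W_1+W_2+W_3)T=V''' .
\end{equation}
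Here $a(A)$ is multiplication by the matrices
$U''(B(x))\oplus(2\eps+\eps^2)$, and a subscript $j$ indicates that an
operator acts on the $j$-th tensor factor. We put $X=W-\Omega$.

By Lemma \ref{lem:bl}, \eqref{eq:riccati} and interior elliptic
estimates, all derivatives of $S$ are polynomially bounded. Also $\LL$
is essentially self-adjoint on $C_0^\infty$, so a smooth $f$ with
$f,\LL f\in L^2(\mu)$ lies in its domain. These facts justify the
computations below for each fixed $L$. They do not enter the constants.

Translations $(\tau_yv)(x)=v(x-y)$ act on
$L^2(\mu;\kk^{\otimes n})$ by
$F\mapsto\tau_y^{\otimes n}F(\tau_{-y}\,\cdot)$, and commute with
$\LL$, $W_j$ and $\nabla$. We say that $F$ has momentum $p$ if this
action multiplies it by $e^{-ip\cdot y}$. In that case the Fourier
component of $F$ at $q$ in any one factor has momentum $p-q$.

\section{The Photon: Model and Statement of Result}
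\label{sec:phdef}

Let $H_f(k)$ be the restriction of $H_f$ to total momentum
$k\in\Lambda^*$, and let
$$
E(k)=\inf\sigma(H_f(k))-E_0 .
$$
For $w\in\hh$ we write $A(w)=\sum_xw(x)\cdot A(x)$. Let $\rho_{L,k}$ be
the sum over $j=1,2,3$ of the spectral measures of $H_f-E_0$ in the
vectors $L^{-3/2}\sum_xe^{ik\cdot x}B_j(x)\psi$. In the free theory
each of the two polarizations contributes to $\rho_{L,k}$ an atom of
weight $\omega(k)/2$.

\begin{theorem}\label{thm:photon}
For every $\kappa>0$ there are $\eps_0>0$ and $C<\infty$ such that the
following holds for $\eps\le\eps_0$, all $L$, and all $k\in\Lambda^*$
with $\omega(k)\ge\kappa$. For every normalized ground state $\Psi$ of
$H_f(k)$ there is a normalized plane wave $w\in\hh$ of momentum $k$
with
$$
\big\|\Psi-\sqrt{2\omega(k)}\,A(w)\psi\big\|\le C\eps .
$$
Moreover $\rho_{L,k}(\{E(k)\})\ge(1-C\eps)\,\omega(k)/2$. On this set
of momenta $|E-\omega|\le\eps\omega$ and $|E(k)-E(p)|\le|k-p|$.
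\end{theorem}

The measure $\rho_L=L^{-3}\sum_k\delta_k\otimes\rho_{L,k}$ on
$\TT^3\times[0,\infty)$ is the Fourier transform of the two-point
function of $B$. Its limit points as $L\to\infty$ are the
K\"all\'en--Lehmann measures of the infinite system.

\begin{corollary}\label{cor:shell}
Let $\eps\le\eps_0$. The measures $\rho_L$ are bounded and tight. For
every weak limit point $\rho$ there is a Lipschitz function $E_\infty$
on $\{\omega>\kappa\}$ such that, over this set of momenta, $\rho$ is
supported in $\{\lambda\ge E_\infty(k)\}$ and
$$
\rho(dk\,d\lambda)\ \ge\ (1-C\eps)\,\frac{\omega(k)}2\,
\delta_{E_\infty(k)}(d\lambda)\,\frac{dk}{(2\pi)^3}.
$$
\end{corollary}

Thus the infinite volume two-point function has a pole along the lower
edge of its spectrum. Ordinary perturbation theory does not give this.
The perturbation is extensive, and for $U=0$ there are states with
additional soft photons within $O(1/L)$ of the one-photon level. The
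interaction may split the two polarizations, and we make no claim for
the upper one.

The proof applies without change to a scalar field, with $D$ the
lattice gradient. It then shows that the phonon of a weakly anharmonic
unpinned quantum crystal is an exact particle.

\section{The Photon: Proof of Results}
\label{sec:phpro}

We write $\lesssim$ for inequalities up to a constant independent of
$L$, $A$ and $\eps$, and we take $\eps$ sufficiently small. Up to and
including Lemma \ref{lem:second} the constants and the smallness
condition are absolute. In the rest of this section they depend on
$\kappa$. Let $E_1(p)$ be the lowest eigenvalue of $K$ on $\hh$-valued
functions of momentum $p$.

The number $\omega(p-q)$ is the Euclidean distance between the points
$(e^{ip_j})_j$ and $(e^{iq_j})_j$ of a sphere in $\C^3$. Therefore
\begin{equation}\label{eq:strict}
\omega(p+q)<\omega(p)+\omega(q)\qquad\text{for }p,q\ne0 .
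\end{equation}
The first lemma is a version at fixed momentum of known eigenvalue
comparisons for log-concave measures, cf.\ \cite{Mi,BJ}.

\begin{lemma}\label{lem:cone}
For all $p$, both $E(p)$ and $E_1(p)$ are at least
$(1-\eps)\omega(p)$. If $p\ne0$, then
$E_1(p)\le\min\{E(p),(1+\eps)\omega(p)\}$, and $K\ge E_1(p)$ on all
$\kk$-valued functions of momentum $p$.
\end{lemma}

\begin{proof}
By \eqref{eq:pull}, $E_1(p)\le E(p)$ for $p\neq0$. Lemma \ref{lem:bl}
gives
$$
\min_{q\ne0}\{E(p-q)+(1-\eps)\omega(q)\}\le E_1(p)\le
\min_{q\ne0}\{E(p-q)+(1+\eps)\omega(q)\}.
$$
The second sentence of the lemma follows from the upper bound, because
$K=\LL+(1+\eps)\Omega$ on $\hh^\perp$. Suppose that
$E(p)<(1-\eps)\omega(p)$ for some $p$, and take such a $p$ with
smallest $E(p)$. Then $p\ne0$. For the $q$ attaining the minimum on the
left we have $E(p-q)<E(p)$, hence $E(p-q)\ge(1-\eps)\omega(p-q)$. This
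contradicts the subadditivity of $\omega$. The lower bound for $E_1$
follows from the one for $E$.
\end{proof}

Fix $z\in\Lambda$. For Hilbert space valued functions on $\Lambda$ put
$\|v\|_\alpha=\|\br{x-z}^\alpha v\|$. The same symbol denotes the
corresponding operator norm. All estimates are uniform in $z$.

\begin{lemma}\label{lem:mult}
Let $m(q)$, $q\in\Lambda^*$, be an operator valued Fourier multiplier
with
$$
\|m(q)\|\lesssim1,\qquad
\|m(q)-m(q')\|\lesssim\Big(\frac{|q-q'|}{|q|+L^{-1}}\Big)^\theta .
$$
If $\theta=1$, then $\|m\|_\alpha\lesssim1$ for $|\alpha|\le1$. If
$\theta=3/4$, then $\|m\|_{1/2}\lesssim1$. Furthermore
\begin{equation}\label{eq:hardy}
\|(\Omega+L^{-1})^{-\alpha}v\|\lesssim\|v\|_\alpha\quad(0\le\alpha\le1),
\qquad \|\Omega^{-1/2}v\|_{1/2}\lesssim\|v\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Take $z=0$. The norm $\|v\|_1$ is equivalent to the sum of the norms of
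$\hat v$ and of its difference quotients on $\Lambda^*$. Hardy's
inequality on $\Z^3$, applied after a smooth cutoff around $q=0$, gives
the first inequality in \eqref{eq:hardy} for $\alpha=1$. For
$\theta=1$, the product rule then gives $\|m\|_1\lesssim1$. The other
values of $\alpha$ follow by duality and interpolation. The second
inequality in \eqref{eq:hardy} is the three lines theorem for
$\br{x}^{1-s}\Omega^{-s}\br{x}^{-1}$, $0\le\operatorname{Re}s\le1$.

Let $\theta=3/4$. Since $L^{-3}\sum_{r\ne0}|r|^{-4}|e^{ir\cdot x}-1|^2$
is comparable to $|x|$, the square of $\|v\|_{1/2}$ is comparable to
$\|v\|^2+L^{-3}\sum_{r\ne0}|r|^{-4}\|\hat v(\cdot+r)-\hat v\|^2$. We
have
$$
L^{-3}\sum_{r\ne0}|r|^{-4}\|m(q+r)-m(q)\|^2\lesssim(|q|+L^{-1})^{-1},
$$
so the claim follows from the product rule and \eqref{eq:hardy}.
\end{proof}

We call $m$ \emph{standard} if the hypothesis holds with $\theta=1$.
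Bounded symbols with derivative $O(1/|q|)$ are standard. Examples are
$D\Omega^{-1}$, $\Omega^s$ with $s\ge0$, and $e^{-t\Omega}$, uniformly
in $t\ge0$. We shall also use a smooth dyadic partition of unity
$P_\sigma$, $\sigma=4,2,1,\frac12,\dots$, on $\{\omega>0\}$, with
$P_\sigma$ supported in $\sigma/2\le\omega\le2\sigma$.

Let $A_t$ be the diffusion with generator $-\LL$ started at $A$, and
let $\EE$ be its expectation. Let $\Phi_{t,s}$ be the propagator of
$\dot g=-W(A_t)g$ on $\kk$, and $\Phi_t=\Phi_{t,0}$. It is a
contraction. It fixes constants and decays exponentially on their
orthogonal complement. Since the drift is $-\nabla S$, the derivative
of $A_t$ with respect to its starting point is $\Phi_t$.

\begin{lemma}\label{lem:ito}
Put $\Gamma_t(A)=\EE\,a(A_t)D\Phi_t$. Then
\begin{align}
X&=\int_0^\infty e^{-t\Omega}D^*\Gamma_t\,dt,\label{eq:X}\\
T[v_1,v_2,v_3]&=\EE\int_0^\infty
V'''(A_t)[\Phi_tv_1,\Phi_tv_2,\Phi_tv_3]\,dt.\label{eq:T}
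\end{align}
If $g_t$ is an adapted $C^1$ path in $\kk$, with $g$ and $\dot g$
uniformly exponentially decaying, then
\begin{equation}\label{eq:cost}
\EE\int_0^\infty\big(\|\dot g\|^2+(g,M(A_t)g)\big)dt
=(g_0,W(A)g_0)+\EE\int_0^\infty\|\dot g+W(A_t)g\|^2dt .
\end{equation}
\end{lemma}

\begin{proof}
Apply It\^o's formula to $e^{-t\Omega}X(A_t)\Phi_t$, to
$T(A_t)[\Phi_tv_1,\Phi_tv_2,\Phi_tv_3]$, and to $(g_t,W(A_t)g_t)$.
Insert \eqref{eq:riccati}, which in the first case reads
$\LL X+\Omega X+XW=D^*aD$. Then take expectations and integrate over
$t$.
\end{proof}

\begin{lemma}\label{lem:X}
Let $s\in\{\frac12,\frac{19}{20}\}$ and $|\alpha|\le1$. For every $A$,
$$
\EE\int_0^\infty t^{1-2s}\|\Omega\Phi_tv\|_\alpha^2\,dt
\lesssim\|\Omega^sv\|_\alpha^2,\qquad
\|\Omega^{s-1}Xv\|_\alpha\lesssim\eps\|\Omega^sv\|_\alpha .
$$
\end{lemma}

\begin{proof}
Put $h_t=\Phi_tv$, $r_t=X(A_t)h_t$ and
$j_t=\Omega^{-1}D^*a(A_t)Dh_t$. By Duhamel's formula, \eqref{eq:X} and
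the Markov property,
$$
\Omega h_t=\Omega e^{-t\Omega}v-\int_0^t\Omega
e^{-(t-\tau)\Omega}r_\tau d\tau,\qquad
r_t=\EE_t\int_t^\infty\Omega e^{-(\tau-t)\Omega}j_\tau d\tau ,
$$
where $\EE_t$ is the conditional expectation given the past. The kernel
$\omega e^{-|t-\tau|\omega}$, as well as its image under
$\omega\partial_\omega$, is dominated by the maximal function. The
latter is bounded on $L^2(t^{1-2s}dt)$ because $|1-2s|<1$. So both
integrals are standard multipliers with values in the operators on this
space. Likewise $\omega^{1-s}e^{-t\omega}$ is a standard multiplier
from $\C$ into it. With
$[g]^2=\EE\int t^{1-2s}\|g_t\|_\alpha^2dt$ we obtain
$$
[\Omega h]\lesssim\|\Omega^sv\|_\alpha+[r],\qquad
[r]\lesssim[j]\lesssim\eps[\Omega h].
$$
Since $[\Omega h]<\infty$, the first claim follows. For the second,
$\Omega^{s-1}Xv=\EE\int\Omega^se^{-t\Omega}j_tdt$, and integration
against $\omega^se^{-t\omega}$ is a standard multiplier from
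$L^2(t^{1-2s}dt)$ to $\C$.
\end{proof}

By a \emph{propagator of duration} $t$ we mean the propagator of
$\dot g=-Wg$ along an arbitrary piecewise continuous path of
configurations, over a time interval of length $t$. Adjoints and
products of propagators are again propagators. From now on $b=9/10$.

\begin{lemma}\label{lem:prop}
If $\Phi$ is a propagator of duration $t$ and $|\alpha|\le1$, then
\begin{gather}
\|\Omega\Phi\|_\alpha+\|\Phi\Omega\|_\alpha\lesssim\br{t}^{-b},\qquad
\|\Omega^{-1/2}\Phi D^*\|_\alpha\lesssim\br{t}^{1-b},\label{eq:p1}\\
\|D\Phi D^*\|+\|\Phi D^*\delta_z\|\lesssim\br{t}^{-2b}.\label{eq:p2}
\end{gather}
Here $\delta_z$ is any unit vector supported at the site $z$.
\end{lemma}

\begin{proof}
Let $g$ solve the equation with $\|g_0\|_\alpha=1$, and let $Y$ be the
supremum of $(t\sigma)^b\|P_\sigma g_t\|_\alpha$ over $t$ and $\sigma$.
It is finite. We apply Lemma \ref{lem:X} to $P_\tau g_t$, with
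$s=19/20$ if $\tau\le\sigma$ and $s=1/2$ if $\tau>\sigma$. This gives
$$
\|P_\sigma Xg_t\|_\alpha\lesssim\eps Y\sum_\tau
\sigma(\tau/\sigma)^{s}(t\tau)^{-b}\lesssim\eps Y\sigma(t\sigma)^{-b}.
$$
On the range of $P_\sigma$ we have
$\|e^{-t\Omega}\|_\alpha\lesssim e^{-t\sigma/4}$. By Duhamel's formula,
$$
\|P_\sigma g_t\|_\alpha\lesssim e^{-t\sigma/4}+\eps Y\int_0^t
\sigma e^{-(t-t')\sigma/4}(t'\sigma)^{-b}dt'
\lesssim(1+\eps Y)(t\sigma)^{-b}.
$$
Hence $Y\lesssim1$, and summation over $\sigma$ gives
$\|\Omega\Phi\|_\alpha\lesssim t^{-b}$. For $t\le1$ we use instead
$\|W\|_\alpha\lesssim1$, which follows from Lemma \ref{lem:X}. The
bound on $\Phi\Omega$ is the dual statement. Duhamel's formula and
Lemma \ref{lem:X} now give
$\|\Omega^{-1/2}\Phi D^*\|_\alpha\lesssim1+\eps\int_0^t\br{t'}^{-b}dt'$.

For \eqref{eq:p2} write $\Phi=\Phi'\Phi''$ with factors of duration
$t/2$. The first bound is then immediate. By \eqref{eq:hardy},
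$\|\Phi D^*\delta_z\|\lesssim\|\Phi'\Omega\|\,\|\Phi''D^*\delta_z\|_1$,
which gives the second.
\end{proof}

The locality of $V'''$ will be used through the following inequality.
If $G'$ is the operator whose columns are the vectors $g'_z$, then
\begin{equation}\label{eq:hs}
\Big\|\sum_zc(z)\,g_z\otimes g_z'\Big\|
\le\|c\|_{\ell^2}\,\sup_z\|g_z\|\;\|G'\| .
\end{equation}
Indeed, the operator with columns $c(z)g_z$ has Hilbert--Schmidt norm
at most $\|c\|_{\ell^2}\sup_z\|g_z\|$. We write $Tv$ for the tensor
$T[\cdot,\cdot,v]$, a function of two sites $x_1,x_2$.

\begin{lemma}\label{lem:T}
For every $A$ we have
$\|\br{x_1-x_2}^{1/2}\Omega_2^{-1}Tv\|\lesssim\eps\|v\|$.
\end{lemma}

\begin{proof}
By \eqref{eq:T}, $Y=\Omega_2^{-1/2}Tv$ is a sum of nine terms of the
form $\EE\int dt\sum_zc(z)g_z\otimes g'_z$, where
$$
g_z=\Phi_t^*D^*\delta_z,\qquad g_z'=\Omega^{-1/2}\Phi_t^*D^*\delta_z',
\qquad\|c\|_{\ell^2}\lesssim\eps\br{t}^{-b}\|v\| ,
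$$
and $\delta_z,\delta'_z$ are coordinate vectors at $z$. By
\eqref{eq:hs} and \eqref{eq:p1} the integrand has norm
$\lesssim\eps\br{t}^{1-3b}\|v\|$, which is integrable. Next let
$r\in\Lambda^*$ and $\theta(x)=e^{ir\cdot(x-z)}$, and write
$$
e^{ir\cdot(x_1-x_2)}-1=(\theta(x_1)-1)\,\theta(x_2)^{-1}
+(\theta(x_2)^{-1}-1).
$$
In the first term $\theta(x_2)^{-1}$ is a unitary operator independent
of $z$ times a phase, and we absorb the phase into $c(z)$. We then
apply \eqref{eq:hs} with $\|(\theta-1)g_z\|\le|r|\,\|g_z\|_1$. In the
second term we apply \eqref{eq:hs} with the two factors exchanged. By
\eqref{eq:p1} both terms obey the previous bound with an additional
factor $|r|$. Taking for $r$ the three generators of $\Lambda^*$, we
get $\|\br{x_1-x_2}Y\|\lesssim\eps\|v\|$. Now apply the second
inequality of \eqref{eq:hardy} in the variable $x_2$, with center
$x_1$.
\end{proof}

We need Lemma \ref{lem:X} at $s=0$, where its proof breaks down. The
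next lemma reaches this endpoint at the cost of a power of the energy.
Let $\br{\LL}=1+\LL$, and for $u\in L^2(\mu;\kk)$ set
$$
\tn{u}_\pm=\|\br{\LL}^{\pm1/4}\br{x-z}^{1/2}u\| .
$$

\begin{lemma}\label{lem:end}
We have
$\tn{(\Gamma_t-\overline\Gamma_t)u}_-\lesssim\eps\br{t}^{-6/5}\tn{u}_+$
and $\|\Omega^{-1}\overline X\|_{1/2}\lesssim\eps$. Consequently
$$
\tn{\Omega^{-1}Xu}_-\lesssim\eps\tn{u}_+ .
$$
\end{lemma}

\begin{proof}
Put $\Gamma_{s,t}=e^{-s\LL}\Gamma_t=\EE\,a(A_{s+t})D\Phi_{s+t,s}$. Let
$n(s,t)$ be the least constant such that, for all $A$ and all unit
vectors $w$,
$$
\sum_j\|\partial_j\Gamma_{s,t}w\|^2\le n(s,t)^2,\qquad
\sum_j\|\partial_j\Gamma_{s,t}^*w\|^2\le n(s,t)^2 .
$$
The derivatives are taken along an orthonormal basis of $\hh_\R$.

\step{1} $\int_0^\infty n(s,t)\,ds\lesssim\eps\br{t}^{-3/2}$.

\medskip\noindent
The derivative of $\Gamma_{s,t}$ in the direction $v$ is the
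expectation of
$$
a'(A_{s+t})[\Phi_{s+t}v]\,D\Phi_{s+t,s}
-\int_0^ta(A_{s+t})D\Phi_{s+t,s+\tau}\,
T(A_{s+\tau})[\Phi_{s+\tau}v]\,\Phi_{s+\tau,s}\,d\tau .
$$
In the second term we insert \eqref{eq:T}, using a new copy of the
diffusion that starts at $A_{s+\tau}$ and runs for a time $t'$. The
matrix elements of both terms between real vectors $w'$ and $w$ are
then averages of trilinear forms
$$
\sum_zU'''_z\big[(D\Phi v)(z),(G_1w')(z),(G_2w)(z)\big],
$$
where $|U_z'''|\le\eps$ and $\Phi$ is a propagator. By \eqref{eq:hs}
such a form contributes to $n(s,t)$ at most a constant times
$\eps\sup_z\|\Phi^*D^*\delta_z\|\,\|G_1\|\,\|G_2\|$.

In the first term $\Phi$ has duration $s+t$, $G_1=1$, and $G_2$ is $D$
times a propagator of duration $t$. In the second term $\Phi$ has
duration $s+\tau+t'$, $G_2$ is $D$ times a propagator of duration
$\tau+t'$, and $G_1=D\Phi'D^*a$ with $\Phi'$ of duration $t-\tau+t'$.
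We apply Lemma \ref{lem:prop} and integrate over $s$. The result is at
most a constant times
$$
\eps\br{t}^{1-3b}+\eps\int_0^td\tau\int_0^\infty dt'\,
\br{\tau+t'}^{1-3b}\br{t-\tau+t'}^{-2b}.
$$
The region $\tau+t'\le t/2$ contributes
$\lesssim\br{t}^{3-3b}\br{t}^{-2b}$ to the integral. Its complement
contributes $\lesssim\br{t}^{1-3b}\br{t}^{2-2b}$. Since $3-5b=-3/2$,
Step 1 follows.

\step{2}
$\|\br{\LL}^{-1/2}(\Gamma_t-\overline\Gamma_t)\br{\LL}^{-1/2}\|
\lesssim\eps\br{t}^{-3/2}$.

\medskip\noindent
We have $\Gamma_t-\overline\Gamma_t=\int_0^\infty\LL\Gamma_{s,t}ds$.
Integration by parts gives
$$
(u',(\Gamma_t-\overline\Gamma_t)u)=\frac12\int_0^\infty\sum_j
\Big((\partial_ju',(\partial_j\Gamma_{s,t})u)
+(u',(\partial_j\Gamma_{s,t})\partial_ju)\Big)ds .
$$
The integrand is bounded by
$n(s,t)(\|\nabla u'\|\|u\|+\|u'\|\|\nabla u\|)$, so Step 1 applies.

\step{3} By \eqref{eq:p1},
$\|\Gamma_t-\overline\Gamma_t\|_1\lesssim\eps\br{t}^{-9/10}$ for every
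$A$. The weights commute with $\LL$, and interpolation halfway between
this bound and Step 2 gives the first claim. By translation invariance
$\overline X$ commutes with $\Omega$. Hence
$\Omega^{-1}\overline X=\Omega^{-1/2}\overline X\Omega^{-1/2}$, and
Lemma \ref{lem:X} gives the second claim. Finally \eqref{eq:X} gives
\begin{equation}\label{eq:fluct}
\Omega^{-1}(X-\overline X)=\int_0^\infty
e^{-t\Omega}\Omega^{-1}D^*(\Gamma_t-\overline\Gamma_t)\,dt ,
\end{equation}
and $e^{-t\Omega}\Omega^{-1}D^*$ is standard, uniformly in $t$.
\end{proof}

We turn to the dependence of $K$ on the momentum. For $r\in\Lambda^*$
put $W^r=e^{-ir\cdot x}We^{ir\cdot x}$, and define $M^r$ and $\Omega^r$
in the same way.

\begin{lemma}\label{lem:second}
For every $A$ we have $W^r+W^{-r}-2W\le C|r|$. More precisely, for
every $\eta>0$,
$$
(v,(W^r+W^{-r}-2W)v)\le C\big(|r|\,\|1_{\{\omega\le\eta\}}v\|^2
+|r|^2\eta^{-2}\|v\|^2\big).
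$$
\end{lemma}

\begin{proof}
Let $g_t=e^{-|r|t}\Phi_tv$, so that $\dot g+Wg=-|r|g$. The matrix $M$
has finite range and bounded entries, hence
$\|M^r+M^{-r}-2M\|\lesssim|r|^2$. We apply \eqref{eq:cost} to $g$ and
to $e^{\pm ir\cdot x}g$, and in the last two cases we drop the
nonnegative integral on the right. This shows that the quantity to be
estimated is at most $C|r|^2\,\EE\int\|g_t\|^2dt$. By \eqref{eq:p1},
$\|\Phi_tv\|\le\|1_{\{\omega\le\eta\}}v\|+C\eta^{-1}\br{t}^{-b}\|v\|$.
This gives the second claim, and $\eta\to\infty$ gives the first.
\end{proof}

We pass from second to first differences as follows. Let $\phi$ be a
real function on $\Lambda^*$. For $s=2^jr$, let $d_j\ge0$ be an upper
bound for $\phi(p+s)+\phi(p-s)-2\phi(p)$ at $p=0$ and at $p=-s$. Then
$\phi(r)-\phi(0)\le\phi(0)-\phi(-r)+d_0$ and
$\phi(0)-\phi(-s)\le\frac12(\phi(0)-\phi(-2s)+d_j)$. Thus
\begin{equation}\label{eq:tel}
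\phi(r)-\phi(0)\le2^{-n}\big(\phi(0)-\phi(-2^nr)\big)
+2\sum_{j=0}^n2^{-j}d_j .
\end{equation}

Now fix $\kappa$. A computation shows that the slope of $\omega$ is at
most $(1-\omega^2/12)^{1/2}$. Integrating along a shortest segment, we
find $\gamma\in(0,\frac14)$ such that
\begin{equation}\label{eq:slope}
\omega(k)-\omega(p)\le(1-4\gamma)|k-p|\qquad
\text{for all $p$, if }\omega(k)\ge\kappa/2 .
\end{equation}
We call $k\in\Lambda^*$ \emph{regular} if $\omega(k)\ge\kappa/2$ and
$$
E_1(p)\ge E_1(k)-(1-2\gamma)|p-k|\qquad\text{for all }p\in\Lambda^*.
$$
We first analyze regular momenta. Afterwards we show that every $k$
with $\omega(k)\ge\kappa$ is regular. Choose $0<r_0<\kappa/16$ such
that $\omega(q)\ge(1-\gamma)|q|$ for $|q|\le4r_0$. Let $\chi(q)$ be
smooth, equal to $1$ for $|q|\le r_0/2$ and to $0$ for $|q|\ge r_0$.

Multiplication by $e^{-ip\cdot x}$ identifies $K$ at momentum $p$ with
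$\LL+W^p$ at momentum $0$. On the $\kk$-valued functions of momentum
$0$ we define
$$
Q(q)=\LL+W^{k-q}+\omega(q)-E_1(k).
$$
If $k$ is regular, then $Q(q)\ge\gamma|q|$ for $|q|\le4r_0$, by Lemma
\ref{lem:cone}.

\begin{lemma}\label{lem:res}
Let $k$ be regular. Then
$m(q)=\chi(q)\omega(q)\br{\LL}^{1/4}Q(q)^{-1}\br{\LL}^{1/4}$, with
$m(0)=0$, satisfies the hypothesis of Lemma \ref{lem:mult} with
$\theta=3/4$.
\end{lemma}

\begin{proof}
Let $0<|q|\le2r_0$. We have
$\br{\LL}\le Q(q)+C\lesssim Q(q)/|q|$, so $m$ is bounded. It remains to
estimate $m(q+r)-m(q)$ for $0<|r|\le|q|/8$. By Lemma \ref{lem:second},
$$
Q(p+s)+Q(p-s)\le2Q(p)+C|s|\qquad\text{for all }p,s .
$$
For $p=q$ and $|s|\le|q|/2$ both terms on the left are nonnegative.
Hence $0\le Q(q+s)\lesssim Q(q)$ for such $s$. In the same way
$Q(q)\lesssim Q(q+r)$.

For a unit vector $w$ put
$\phi(s)=(w,Q(q)^{-1/2}Q(q+s)Q(q)^{-1/2}w)$. This function is bounded
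for $|s|\le|q|/2$, and its second differences of step $s$ are at most
$C|s|/|q|$. Choose $n$ with $|q|/8<2^n|r|\le|q|/4$, and apply
\eqref{eq:tel} to $\phi$ and to $\phi(r-\cdot)$. We obtain
$$
\|Q(q)^{-1/2}(Q(q+r)-Q(q))Q(q)^{-1/2}\|\lesssim(n+1)|r|/|q|
\lesssim(|r|/|q|)^{3/4}.
$$
The resolvent identity completes the proof.
\end{proof}

For functions with values in $\kk\otimes\kk$ we define
$\tn{\cdot}_\pm$ with the weight $\br{x_1-x_2}^{1/2}$. These norms are
invariant under exchange of the two factors. Lemma \ref{lem:end}
applies in either variable, with the other one as center.

\begin{lemma}\label{lem:apriori}
Let $k$ be regular. Let $F\in D(\LL)$ have momentum $k$, take values in
$\hh\otimes\hh$, and be symmetric or antisymmetric. If
$(\LL+W_1+W_2-E_1(k))F=Y$, then
$\tn{F}_+\lesssim\tn{\Omega_2^{-1}Y}_-$.
\end{lemma}

\begin{proof}
Put $Z=\tn{\Omega_2^{-1}Y}_-+\eps\tn{F}_+$, and write
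$$
F=\chi_2F+(1-\chi_2)\chi_1F+F',\qquad F'=(1-\chi_1)(1-\chi_2)F .
$$
Multiply by $e^{-ik\cdot x_1}$ and take the Fourier transform in
$x_2-x_1$. Then $\LL+W_1+\Omega_2-E_1(k)$ becomes $Q(q)$, and
$$
\chi_2F=\chi\,\omega\,Q^{-1}\,\Omega_2^{-1}(Y-X_2F).
$$
Lemmas \ref{lem:mult}, \ref{lem:end} and \ref{lem:res} give
$\tn{\chi_2F}_+\lesssim Z$. By symmetry $\tn{\chi_1F}_+\lesssim Z$. The
remaining part satisfies
$$
(\LL+\Omega_1+\Omega_2-E_1(k))F'=(1-\chi_1)(1-\chi_2)(Y-X_1F-X_2F).
$$
On the Fourier component $(q_1,q_2)$, Lemma \ref{lem:cone} bounds the
operator on the left from below by
$$
(1-\eps)\omega(k-q_1-q_2)+\omega(q_1)+\omega(q_2)-(1+\eps)\omega(k).
$$
For $|q_1|,|q_2|\ge r_0/4$ this is at least a positive constant, by
\eqref{eq:strict} and compactness. At fixed $q_1+q_2$, the inverse of
the operator, multiplied by $(1-\chi_1)(1-\chi_2)\br{\LL}^{1/2}$, is
therefore a bounded Lipschitz function of $q_2$. It is thus a standard
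multiplier in $x_2-x_1$, and $\tn{F'}_+\lesssim Z$. Altogether
$\tn{F}_+\lesssim Z$, and the finite quantity $\eps\tn{F}_+$ can be
absorbed.
\end{proof}

\begin{lemma}\label{lem:ground}
Let $k$ be regular, and let $u$ be a normalized $\hh$-valued solution
of $Ku=E_1(k)u$ with momentum $k$. Then $\|u-\overline u\|\lesssim\eps$
and $\|\Omega^{-1/2}u\|\lesssim1$. Moreover $E(k)=E_1(k)$, and
\begin{equation}\label{eq:boost}
E_1(k+r)\le E_1(k)+(1-3\gamma)|r|\qquad\text{for }|r|\le\eps^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Differentiation gives $(\LL+W_1+W_2-E_1(k))\nabla u=-Tu$. The right
side is symmetric, so by Lemma \ref{lem:apriori} the antisymmetric part
of $\nabla u$ vanishes. For the symmetric part, Lemmas
\ref{lem:apriori} and \ref{lem:T} and \eqref{eq:hardy} give the soft
photon bound
$$
\|\Omega_1^{-1/2}\nabla u\|=\|\Omega_2^{-1/2}\nabla u\|
\lesssim\tn{\nabla u}_+\lesssim\eps .
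$$
Now \eqref{eq:poincare} gives $\|u-\overline u\|\lesssim\eps$. For
$|q|\le r_0$ the component $\hat u(q)$ has momentum $k-q$, so
$\|\hat u(q)\|\lesssim\|\nabla\hat u(q)\|$ by Lemma \ref{lem:cone}.
Hence $\|\Omega^{-1/2}u\|\lesssim1$.

Since $\nabla u$ is symmetric, $u=\nabla g$ for some $g$. By
\eqref{eq:poincare} we may take $g\in L^2(\mu)$ with mean zero, and
then $g$ has momentum $k$. By \eqref{eq:pull} the function
$\LL g-E_1(k)g$ is constant, hence zero. Thus $E(k)=E_1(k)$.

To prove \eqref{eq:boost} let $r\neq0$ and $\phi(s)=(u,W^su)$. With
$e^{ir\cdot x}u$ as a trial function, Lemma \ref{lem:cone} gives
$E_1(k+r)-E_1(k)\le\phi(r)-\phi(0)$. Choose $n\ge0$ with
$\eps^{1/2}\le2^n|r|<2\eps^{1/2}$. Let $s=2^jr$, $j\le n$, and
$\eta=|s|^{1/3}$. For $p\in\{0,-s\}$,
$$
\|1_{\{\omega\le\eta\}}e^{ip\cdot x}u\|^2
\le2\eta\|\Omega^{-1/2}u\|^2\lesssim\eta .
$$
By Lemma \ref{lem:second} we may therefore take $d_j=C|2^jr|^{4/3}$ in
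\eqref{eq:tel}. The constant $\overline u$ is a plane wave of momentum
$k$, and $\|X\|\lesssim\eps$. So \eqref{eq:slope} yields
$$
\phi(0)-\phi(-2^nr)\le\omega(k)-\omega(k-2^nr)+C\eps
\le(1-4\gamma)2^n|r|+C\eps .
$$
By \eqref{eq:tel}, $\phi(r)-\phi(0)\le(1-4\gamma+C\eps^{1/6})|r|$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:photon}.}
Let $\omega(k)\ge\kappa$, and let $k'$ minimize
$E_1(p)+(1-2\gamma)|p-k|$ over $p\in\Lambda^*$. In particular
\begin{equation}\label{eq:touch}
E_1(k')+(1-2\gamma)|k'-k|\le E_1(k).
\end{equation}
Lemma \ref{lem:cone} and \eqref{eq:slope} now give
$|k'-k|\lesssim\eps$. Hence $\omega(k')\ge\kappa/2$, and by minimality
and the triangle inequality $k'$ is regular. We may thus apply
\eqref{eq:boost} at $k'$ with $r=k-k'$. This is compatible with
\eqref{eq:touch} only if $k'=k$. So $k$ is regular, and
$E(k)=E_1(k)$. The last sentence of the theorem follows from this and
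Lemma \ref{lem:cone}.

Let $\Psi=f\psi$ be a normalized ground state, and abbreviate $E=E(k)$.
Lemma \ref{lem:ground} applies to $u=(2E)^{-1/2}\nabla f$. The function
$f-\sqrt{2E}A(\overline u)$ has momentum $k$, and there $\LL\ge E$.
Therefore
$$
\|f-\sqrt{2E}\,A(\overline u)\|\le\|u-\overline u\|\lesssim\eps .
$$
This gives the first claim, with $w=\overline u/\|\overline u\|$.
Finally let $\beta_j=L^{-3/2}\sum_xe^{ik\cdot x}B_j(x)$. Its gradient
is constant, so
$(f,\beta_j)=(2E)^{-1}(\nabla f,\nabla\beta_j)
=(2E)^{-1/2}(\overline u,\nabla\beta_j)$. Hence
$$
\rho_{L,k}(\{E\})\ge\sum_j|(f,\beta_j)|^2
=\frac{\|\curl\overline u\|^2}{2E}
=\frac{\omega(k)^2\|\overline u\|^2}{2E}
\ge(1-C\eps)\frac{\omega(k)}2 .
$$
\qed

\medskip
\noindent{\it Proof of Corollary \ref{cor:shell}.}
The first moment of $\rho_{L,k}$ is
$\frac12\sum_j\|\nabla\beta_j\|^2=\omega(k)^2$. By Lemma
\ref{lem:cone} its mass is at most $2\omega(k)$. This gives boundedness
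and tightness. Extend $E$ from
$\Lambda^*\cap\{\omega\ge\kappa\}$ to a function on $\TT^3$ with
Lipschitz constant $1$. Along a subsequence these functions converge
uniformly to some $E_\infty$. The measure $\rho_L$ has no mass below
the graph of $E$. Over $\{\omega>\kappa\}$ it dominates
$\frac12(1-C\eps)L^{-3}\sum_k\omega(k)\delta_{(k,E(k))}$. Both
properties pass to the limit. \qed

\section{The Electron: Model and Statement of Result}
\label{sec:eldef}

We now couple a spinless particle of charge $e\in\R$ and mass $m\ge4$
to the field. The condition on $m$ makes it slower than light. With
$\hat\jmath$ the $j$-th unit vector, the covariant shifts are
$(S_j\Psi)(A,x)=e^{ieA_j(x)}\Psi(A,x+\hat\jmath)$. The Hamiltonian on
$L^2(\hh_\R)\otimes\ell^2(\Lambda)$ is
$$
H=\frac1{2m}\sum_{j=1}^3(2-S_j-S_j^*)+H_f-E_0 .
$$
It commutes with joint translations of particle and field. For every
total momentum $\xi\in\Lambda^*$ choose a normalized ground state
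$\Psi_\xi$, and let $\cE(\xi)$ be its energy. Its velocity $v=v(\xi)$
has components $v_j=m^{-1}\operatorname{Im}(\Psi_\xi,S_j\Psi_\xi)$. We
write $v\cdot\sin q=\sum_jv_j\sin q_j$.

The operator $\overline W$ is a Fourier multiplier with matrix symbol
$\overline W(q)$. On $\hh$ it equals
$2\int\nabla S\otimes\nabla S\,d\mu$, twice the vacuum covariance of
the transversal electric field. We define the cloud $\zeta\in\hh$ and
the Faddeev--Kulish state by
\begin{gather*}
\hat\zeta(q)=-eL^{-3/2}\big(\overline W(q)-v\cdot\sin q\big)^{-1}\Pi(q)v
\qquad(q\ne0),\\
\Psi^{\rm FK}_\xi(A,x)=e^{i\xi\cdot x}e^{A(\tau_x\zeta)}\psi(A).
\end{gather*}
For $U=0$ this is the coherent state of \cite{FK}.

\begin{theorem}\label{thm:electron}
There are absolute constants $\eps_0>0$, $C$ and $L_0$ with the
following property. For $\eps\le\eps_0$ and $L\ge L_0$ there are
numbers $\nu(\xi)\ge0$ with $L^{-3}\sum_\xi\nu(\xi)^2\le C$ such that
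$$
\inf_{c\in\C}\|\Psi_\xi-c\,\Psi_\xi^{\rm FK}\|\le|e|\,\nu(\xi).
$$
If $e\ne0$ and $v(\xi)\ne0$, then
$$
\big|(L^{-3/2}e^{i\xi\cdot x}\psi,\Psi_\xi)\big|^2
\le C\,\frac{1+e^2\nu(\xi)^2}{e^2|v(\xi)|^2\log L}\;.
$$
\end{theorem}

In particular, for all but a fraction $C|e|$ of the momenta the dressed
electron lies within $|e|^{1/2}$ of a Faddeev--Kulish state, however
large the volume. The second inequality is a counterpart of the theorem
of \cite{HH} for the interacting vacuum.

\section{The Electron: Proof of Result}
\label{sec:elpro}

All constants in this section are absolute. Write
$\Psi_\xi=e^{i\xi\cdot x}f\psi$. Then $f$ has momentum $0$, and it is a
ground state, with energy $\cE=\cE(\xi)$, of
$$
H(\xi)=\LL+\frac1{2m}\sum_j(2-e^{i\xi_j}S_j-e^{-i\xi_j}S_j^*)
$$
on the functions of momentum $0$. With $J_j=\partial_{\xi_j}H(\xi)$ we
have $v_j=(f,J_jf)$ and
\begin{equation}\label{eq:taylor}
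H(\xi-q)=H(\xi)-J\cdot\sin q+\sum_j(1-\cos q_j)\,\partial_{\xi_j}^2H(\xi).
\end{equation}
Since $m\ge4$, we have $|v|\le\frac12$ and
$\|H(\xi-q)-H(\xi)\|\le\omega(q)/2$. Put $\varphi_j=(J_j-v_j)f$ and
$$
N_\sigma(\xi)=\sum_j(\varphi_j,(H(\xi)-\cE+\sigma)^{-1}\varphi_j).
$$
We control this quantity by second differences of the energy. The idea
is taken from Hasler and Siebert \cite{HS}.

\begin{lemma}\label{lem:avg}
If $P_\sigma\ne0$, then $L^{-3}\sum_\xi N_\sigma(\xi)\lesssim1$.
\end{lemma}

\begin{proof}
Since $N_\sigma\lesssim1/\sigma$, we may assume that $\sigma$ is small.
Fix $j$, and choose $r\in(0,1]$ comparable to $\sigma$ with
$r\hat\jmath\in\Lambda^*$. Let
$g=(H(\xi)-\cE+\sigma)^{-1}\varphi_j$ and $N=(\varphi_j,g)$. Then
$g\perp f$, $\|g\|^2\le N/\sigma$, and $r\|g\|\lesssim1$. For $0<t\le1$
the vector $f\mp t\sin r\,g$ has norm between $1$ and a constant. By
\eqref{eq:taylor}, the quadratic form of
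$H(\xi\pm r\hat\jmath)-\cE\mp v_j\sin r$ in this vector is at most
$(Ct^2-2t)N\sin^2r+Cr^2$. Taking $t$ small and adding the two cases, we
find $c>0$ with
$$
\cE(\xi+r\hat\jmath)+\cE(\xi-r\hat\jmath)-2\cE(\xi)\le r^2(C-cN).
$$
The sum of the left side over $\xi\in\Lambda^*$ is zero.
\end{proof}

The gradient of $f$ depends on the position $x$ of the particle and on
a site $y$. We subtract the cloud, and set
$G(x,y)=\nabla f(x,y)-\zeta(y-x)f(x)$. The norms $\tn{\cdot}_\pm$ and
the Fourier transform now refer to $y-x$.

\begin{lemma}\label{lem:cloud}
We have $\|\Omega^{-1/2}G\|\le|e|\nu(\xi)$, where
$\nu=C\big(1+\sum_\sigma(\sigma N_\sigma)^{1/2}\big)$ and the sum is
over those $\sigma$ with $P_\sigma\neq0$.
\end{lemma}

\begin{proof}
Let $R(q)=(H(\xi-q)+\omega(q)-\cE)^{-1}$ for $q\ne0$. Then
$\|R(q)\|\le2/\omega(q)$, and by the resolvent identity
$\omega\br{\LL}^{1/4}R\br{\LL}^{1/4}$ is a standard multiplier. The
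gradient of the kinetic energy has Fourier transform
$eL^{-3/2}\Pi(q)J^q$, where $J_j^q-J_j$ is $e^{iq_j}-1$ times a bounded
operator independent of $q$. We differentiate $H(\xi)f=\cE f$ and use
\eqref{eq:pull} and the definition of $\zeta$. This gives
\begin{gather}
G=-R\big(Y+(X-\overline X)\zeta f+XG\big),\label{eq:G}\\
\hat Y(q)=eL^{-3/2}\Pi(q)(J^q-v)f
+\hat\zeta(q)\big(H(\xi-q)-H(\xi)+v\cdot\sin q\big)f .\nonumber
\end{gather}
By Lemma \ref{lem:end}, $\tn{RXG}_+\lesssim\eps\tn{G}_+$. The symbol
$\omega/(\omega-v\cdot\sin q)$ is standard, and
$\|\Omega^{-1}\overline X\|_{1/2}\lesssim\eps$. So by a Neumann series
$\Omega(\overline W-v\cdot\sin q)^{-1}$ is bounded in
$\|\cdot\|_{1/2}$. We shall also use
$\|P_\sigma\delta_0\|_{1/2}\lesssim\sigma$, which follows from
$\|P_\sigma\delta_0\|\lesssim\sigma^{3/2}$ and
$\|P_\sigma\delta_0\|_1\lesssim\sigma^{1/2}$.

\step{1} $\tn{RY}_+\lesssim|e|(1+\sum_\sigma(\sigma N_\sigma)^{1/2})$.

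\medskip\noindent
By \eqref{eq:taylor}, $\hat Y(q)$ is a finite sum of terms
$$
eL^{-3/2}n(q)\varphi_j\qquad\text{and}\qquad
eL^{-3/2}n(q)\omega(q)\varphi .
$$
Here $\varphi$ is independent of $q$ with $\|\varphi\|\lesssim1$. The
$\C^3$-valued multipliers $n$ are bounded in $\|\cdot\|_{1/2}$ and
commute with $R$. Terms of the second kind contribute $\lesssim|e|$. A
term of the first kind is decomposed dyadically. The symbol
$\sigma^{1/2}\br{\LL}^{1/4}R(q)(H(\xi)-\cE+\sigma)^{1/2}$, smoothly cut
off to a dyadic neighborhood of the support of $P_\sigma$, is standard.
Hence the piece at scale $\sigma$ contributes
$\lesssim|e|\sigma^{-1/2}\|P_\sigma\delta_0\|_{1/2}N_\sigma^{1/2}$.

\step{2} $\tn{R(X-\overline X)\zeta f}_+\lesssim|e|$.

\medskip\noindent
Let $\zeta_\sigma=P_\sigma\zeta$. Then
$\|\zeta_\sigma\|_{1/2}\lesssim|e|$. Since $(f,\LL f)\le\cE\lesssim1$,
we also have $\tn{\zeta_\sigma f}_+\lesssim|e|$. We use
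\eqref{eq:fluct} and split the integral at $t_0=\sigma^{-1/2}$. By
Lemma \ref{lem:end} the part $t>t_0$ contributes
$\lesssim|e|t_0^{-1/5}$ to
$\tn{\Omega^{-1}(X-\overline X)\zeta_\sigma f}_-$. By the
Cauchy--Schwarz inequality and Lemma \ref{lem:X} with $s=\frac12$, the
part $t\le t_0$ contributes
$\lesssim t_0^{1/2}\|\Omega^{1/2}\zeta_\sigma\|_{1/2}
\lesssim|e|(t_0\sigma)^{1/2}$. Both bounds are summable over $\sigma$.

\medskip\noindent
We insert these estimates into \eqref{eq:G}, absorb the finite quantity
$\eps\tn{G}_+$, and apply \eqref{eq:hardy}.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:electron}.}
Lemma \ref{lem:avg} and Minkowski's inequality give the mean square
bound on $\nu$. Write $f(A,0)=e^{A(\zeta)}g(A)$, so that
$e^{A(\zeta)}\nabla g=G(0,\cdot)$. Inequality \eqref{eq:poincare} for
the measure $|e^{A(\zeta)}|^2d\mu$ provides $c\in\C$ with
$$
\|f(\cdot,0)-c\,e^{A(\zeta)}\|\le\|\Omega^{-1/2}G(0,\cdot)\| .
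$$
We translate this inequality to every $x$ and sum the squares. Lemma
\ref{lem:cloud} then gives the first claim.

For the second, let $f_0=L^{-3/2}$, $n=\|\Omega^{-1/2}\zeta\|^2$, and
$h(x,y)=(\Omega^{-1}\zeta)(y-x)f_0$. Then
$n\,(f_0,f)=(\nabla^*h,f)-(h,G)$. Since $h$ does not depend on $A$, we
have $\|\nabla^*h\|^2=2(h,\overline Wh)\lesssim n$. Also
$|(h,G)|\le n^{1/2}|e|\nu$. Therefore
$|(f_0,f)|^2\lesssim(1+e^2\nu^2)/n$. For small $q$ with
$|q\cdot v|\le\frac12|q||v|$ we have $|\Pi(q)v|^2\ge\frac12|v|^2$, so
for $L\ge L_0$
$$
n\gtrsim e^2L^{-3}\sum_{q\ne0}\frac{|\Pi(q)v|^2}{\omega(q)^3}
\gtrsim e^2|v|^2\log L .
$$
\qed

\end{document}
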